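# Products of twisted modular $L$-values beyond the Weyl bound

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. A review of automorphic forms over totally real fields
3. Base change
4. The twisted $L$-function as a period
5. Evaluation of the local kernels
6. The amplified inequality
7. Estimation of the singular terms
8. Estimation of the $L$-value – Conclusion
9. Bilinear forms $\mathcal H$
10. Estimation of $\Sigma(\mathbf z,\psi)$

## 1. Introduction

Let $f$ be a fixed primitive cusp form with trivial nebentypus, either holomorphic or a Maass form. Let $L_f(s,\chi)$ be the $L$-function of its twist by a Dirichlet character $\chi$ of conductor $q$. On the line $\operatorname{Re}s=\frac12$ the Lindelöf hypothesis predicts the bound $q^\varepsilon$, whereas convexity gives $q^{\frac12+\varepsilon}$. The exponent $\frac12$ was first reduced by Duke, Friedlander and Iwaniec [DFI], and it was brought down to $\frac38$ by Bykovskii [By] and by Blomer and Harcos [BH]. For real $\chi$, at the central point, Conrey and Iwaniec [CI] obtained the Weyl bound

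$$(1.1)\qquad L_f(\tfrac12,\chi)\ll q^{\frac13+\varepsilon}$$

by estimating a cubic moment of nonnegative central values. They reported that their attempts to go further by amplification had failed. Their method has since been extended widely (see [Yo], [PY]), with the same exponent.

More is known when the conductor can be broken into pieces. For high powers of a fixed prime the Weyl bound holds for all characters [BM], [MS], and certain short sums can be estimated more sharply [GM]. The Weyl exponent has been passed for Dirichlet $L$-functions to powerful or smooth moduli [Mi], [Ir], and for $L_f(\frac12+it)$ in the $t$-aspect [HMSS]. None of these methods applies to a prime conductor. The recently announced results on zeros of $L$-functions of degree one, such as [OA], do not cover general cusp forms, and we make no use of them.

In this paper we pass the exponent $\frac13$ for every squarefree conductor, primes included, at the price of multiplying together a bounded number of twists. The character need not be real, and the point need not be central.

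Throughout, $s$ is a fixed point with $\operatorname{Re}s=\frac12$, and $f$ is not dihedral. A product of Dirichlet characters means the primitive character which induces it.

THEOREM 1.1. *Let $\mathcal X$ be a group of four even real Dirichlet characters. Let $q$ be a prime such that $\eta(q)=1$ for all $\eta\in\mathcal X$, and let $\chi$ be any nonprincipal character modulo $q$. Then*

$$(1.2)\qquad \prod_{\eta\in\mathcal X}|L_f(s,\chi\eta)|\ll q^{\frac43-\frac1{120}+\varepsilon},$$

*where the implied constant depends on $f,s,\mathcal X$ and $\varepsilon$.*

Write $\chi_d$ for the Kronecker symbol of a fundamental discriminant $d$. For a prime $q>13$, the group generated by $\chi_5,\chi_8,\chi_{13}$ has a subgroup of order four which is trivial at $q$. Hence for every such $q$ and every $\chi$ at least one $d\in\{1,5,8,13,40,65,104,520\}$ satisfies

$$L_f(s,\chi\chi_d)\ll q^{\frac13-\frac1{480}+\varepsilon}.$$

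This is not caused by forced vanishing. If $f$ has level one and $\chi$ is real, the eight root numbers are equal.

Larger groups give a better exponent and require no splitting condition. We call $\chi$ *admissible* if its conductor divides four times a squarefree number. All real characters are admissible, and so are products of admissible characters.

THEOREM 1.2. *Let $\mathcal X$ be a group of $r$ even real Dirichlet characters. For any admissible character $\chi$ of conductor $q$,*

$$(1.3)\qquad \prod_{\eta\in\mathcal X}|L_f(s,\chi\eta)|^{1/r}\ll q^{\frac{24}{73}+\frac1r+\varepsilon},$$

*where the implied constant depends on $f,s,\mathcal X$ and $\varepsilon$.*

Here $\frac{24}{73}=\frac13-\frac1{219}$. It follows that the Weyl bound can be improved for almost all members of an arbitrarily short family.

COROLLARY 1.3. *Fix $\varepsilon>0$. The number of positive fundamental discriminants $d\leqslant x$ for which*

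$$(1.4)\qquad |L_f(s,\chi\chi_d)|>(qd)^{\frac{24}{73}+\varepsilon}$$

*is $o(x)$ as $x\to\infty$, uniformly over all admissible characters $\chi$, where $q$ is the conductor of $\chi$.*

Thus $x$ may grow as slowly as we please in terms of $q$. By comparison, the quadratic large sieve [H-B2] gives a bound below $(qd)^{1/3}$ for almost all $d\leqslant x$ only when $x$ exceeds $q^{1/2}$.

Let $f$ have level one and weight $2\ell$, and let $\sum c(n)n^{\frac\ell2-\frac14}e(nz)$ be the corresponding form of weight $\ell+\frac12$ in the Kohnen space. By [KZ], $|c(|D|)|^2$ is a constant multiple of $L_f(\frac12,\chi_D)$ for fundamental $D$ with $(-1)^\ell D>0$. The exponent $\frac16$ which (1.1) yields for these coefficients is therefore improved as follows.

COROLLARY 1.4. *Let $q>0$ be such that $(-1)^\ell q$ is a fundamental discriminant. Uniformly in $q$, all but $o(x)$ of the positive fundamental discriminants $d\leqslant x$ prime to $q$ satisfy*

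$$(1.5)\qquad |c(dq)|\leqslant (dq)^{\frac{12}{73}+\varepsilon}.$$

We do not improve (1.1) for a single prescribed twist of prime conductor. Our bounds do not say which factor in (1.2) is small.

The results above come from an estimate for individual $L$-functions over number fields.

THEOREM 1.5. *Let $F$ be a totally real field and $\Pi$ a cuspidal representation of $\mathrm{PGL}_2$ over $F$. Let $\xi$ be a Hecke character of finite order and conductor $\mathfrak{abc}$, where the three ideals are pairwise coprime and $\mathfrak{ab}$ is squarefree. Put $A=N\mathfrak a$, $B=N\mathfrak b$ and $Q=AB$. For any integer $k\geqslant2$ and any $1\leqslant M\leqslant Q$,*

$$(1.6)\qquad |L(s,\Pi\otimes\xi)|^2\ll Q^\varepsilon\Big\{\frac BM+AB^{\frac12}M\Big(\frac1{M^{2k-2}}+\frac{B^{\frac12}}{A^2M^2}+\frac1{B^{\frac12}}\Big)^{\frac1{2k}}\Big\},$$

*where the implied constant depends on $F,\Pi,\mathfrak c,s,k$ and $\varepsilon$.*

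COROLLARY 1.6. *Suppose in addition that $F$ is Galois of degree $r$, and that every element of its Galois group has order at most $e$. For any admissible Dirichlet character $\chi$ of conductor $q$,*

$$(1.7)\qquad L(s,\Pi\otimes\chi\circ N)\ll q^{\frac{24}{73}r+\frac e2+\varepsilon}.$$

The Weyl bound here would be $q^{r/3+\varepsilon}$. So over a real multiquadratic field of degree at least $256$, each $\Pi$ satisfies a sub-Weyl bound for every twist by a Dirichlet character of prime conductor.

There are two ideas in the proof. The first is that the product (1.2) is one $L$-function over a quartic field, and in that field $q$ is no longer prime. Methods for factorable moduli, which originate with Heath-Brown [H-B1], then become available. This does not work for the fourth power of a single $L$-value, because we use repeatedly that a nonzero element of an ideal has large norm, and this fails in the ring $\mathbb Z^4$.

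The second idea concerns the cost of amplification. We treat the primes of $\mathfrak a$ and of $\mathfrak b$ differently, in effect placing $\Pi$ in a family of level $\mathfrak b$ only. With no amplifier this gives $B+AB^{1/2}$ in (1.6), which is the Weyl bound when $A=Q^{1/3}$. An amplifier of length $M$ divides the first term by $M$, and ordinarily it multiplies the second by $M$. However, all the determinants which occur in the principal off-diagonal term are divisible by $\mathfrak a^2$. That term is therefore a bilinear form whose matrix splits into $A^2$ blocks, each carrying the same amplifier coefficients. Averaging a high moment over the blocks, we show that a typical block has small operator norm. For a short amplifier the cost drops from $M$ to $M^{1/k}$.

Several ingredients are borrowed. Amplification is due to [DFI], and we use it in the pointwise form of Iwaniec and Sarnak [IS]. The treatment of the twisted $L$-function as a period follows Venkatesh [Ve]. Correlation sums like our $K_0$ appear in [By] and [FKM1]. Averaging high moments over translates goes back to Burgess [Bu], and traces of powers of a matrix are a classical tool, recently applied to bilinear forms with Kloosterman sums (see [BP]). The complete sums are estimated by the theorems of Deligne [De] and Katz [Ka], along the lines of [FKM2].

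## 2. A review of automorphic forms over totally real fields

Let $F$ be totally real of degree $r$, with ring of integers $\mathcal O$, different $\mathfrak D$ and adele ring $\mathbb A$. We regard $F$ as a subset of $\mathbb R^r$. A *box of size* $V$ is a product of $r$ intervals whose half-lengths have product $V$. It is *centered* if its center is the origin. We denote by $\mathcal B(V)$ the centered cube of size $V$. Implied constants may depend on the parameters listed in Theorem 1.5, and $\varepsilon$ may change from line to line.

LEMMA 2.1. *Let $\mathfrak d$ be a fractional ideal.*

(a) *A box of size $V$ contains $O(1+V/N\mathfrak d)$ points of any coset of $\mathfrak d$.*

(b) *A centered box of size $V$ contains $O(V/N\mathfrak d)$ nonzero points of $\mathfrak d$.*

(c) *A nonzero $m\in\mathcal O$ has $O((V_1V_2)^\varepsilon)$ factorizations $m=ad$ with $a,d\in\mathcal O$ in given centered boxes of sizes $V_1,V_2$.*

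*Proof.* A nonzero element of $\mathfrak d$ has norm at least $N\mathfrak d$ in absolute value. So a box of size less than $2^{-r}N\mathfrak d$ contains at most one point of a coset, and (a) follows by subdivision. For the same reason there are no points in (b) unless $V\geqslant N\mathfrak d$, and then (a) applies.

In (c) we may assume $|Nm|\leqslant V_1V_2$, so there are $O((V_1V_2)^\varepsilon)$ possibilities for the ideal $(a)$. The numbers $\log|a|_v$ are confined to intervals of total length $\log(V_1V_2/|Nm|)$. By the unit theorem each ideal has $O((\log 2V_1V_2)^{r-1})$ such generators. □

Let $G=\mathrm{PGL}_2$ and $a(y)=\left(\begin{smallmatrix}y&0\\0&1\end{smallmatrix}\right)$. We give $U_{\mathfrak p}=G(\mathcal O_{\mathfrak p})$ measure one. Fix a finite set $S$ of places which contains the infinite places, the divisors of $2\mathfrak{cD}$ and the ramified places of $\Pi$. We take $S$ so large that the ring $\mathcal O_S$ of $S$-integers is principal. Put $F_S=\prod_{v\in S}F_v$.

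Let $\psi$ be the standard character of $\mathbb A/F$. A factorizable vector $\varphi\in\Pi$ has a Whittaker function $W=\prod W_v$, and

$$(2.1)\qquad \varphi(a(y))=\sum_{\nu\in F^\times}W(a(\nu y)).$$

For $\mathfrak p\notin S$ we let $W^0_{\mathfrak p}$ be the spherical function with $W^0_{\mathfrak p}(1)=1$. We have $W^0_{\mathfrak p}(a(y))=\lambda(\mathfrak p^j)N\mathfrak p^{-j/2}$ if $j=v_{\mathfrak p}(y)\geqslant0$, and the value is zero if $j<0$. For this and for the theory of zeta integrals we refer to [JL].

For $\mathfrak n$ prime to $S$, let $T_{\mathfrak n}$ be $N\mathfrak n^{-1/2}$ times the characteristic function of the elements of $G(\mathbb A^S)$ represented by integral matrices whose determinant generates $\mathfrak n$. It acts on spherical vectors by the real number $\lambda(\mathfrak n)$. For prime ideals $\mathfrak l,\mathfrak l'$ we have

$$(2.2)\qquad T_{\mathfrak l}*T_{\mathfrak l'}=T_{\mathfrak{ll}'}+\mathbf 1_{\mathfrak l=\mathfrak l'}T_{\mathcal O}.$$

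Let $\mathfrak l$ run over the primes with $M<N\mathfrak l\leqslant2M$, where $M$ is large. The prime number theorem for $L(s,\Pi\times\Pi)$ gives $\sum\lambda(\mathfrak l)^2\gg M/\log M$, the prime powers being negligible by [BB]. Rankin–Selberg theory for the symmetric square lift [GJ] gives $\sum\lambda(\mathfrak l)^4\ll M^{1+\varepsilon}$. Hence by Hölder's inequality

$$(2.3)\qquad \sum_{M<N\mathfrak l\leqslant2M}|\lambda(\mathfrak l)|\gg M^{1-\varepsilon}.$$

## 3. Base change

In this section we derive the other results from Theorem 1.5. Up to a constant, the expression in braces in (1.6) equals

$$(3.1)\qquad BM^{-1}+AB^{\frac12}M^{\frac1k}+A^{1-\frac1k}B^{\frac12+\frac1{4k}}M^{1-\frac1k}+AB^{\frac12-\frac1{4k}}M.$$

Let $\chi$ be admissible of conductor $q$, and put $\xi=\chi\circ N$. Let $q_0$ be the product of the odd primes dividing $q$ which are unramified in $F$. Since the norm map between finite fields is surjective, $\xi$ has conductor $q_0\mathfrak c$, where $\mathfrak c$ is prime to $q_0$ and lies in a finite set depending only on $F$. The ideal $q_0\mathcal O$ is squarefree, of norm $Q\asymp q^r$.

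*Proof of Corollary* 1.6. Every prime factor of $q_0\mathcal O$ has norm at most $q^e$. So we can write $q_0\mathcal O=\mathfrak{ab}$ with $Q^{21/73}q^{-e}\leqslant A\leqslant Q^{21/73}$. Take $k=4$ and $M=Q^{4/73}$. The first term of (3.1) is at most $Q^{48/73}q^e$. For fixed $Q$ the other three terms increase with $A$. At $A=Q^{21/73}$ they are $Q^{48/73}$, $Q^{48/73}$ and $Q^{191/292}$. This gives (1.7). □

*Proof of Theorems* 1.1 *and* 1.2. Let $F$ be the real multiquadratic field whose character group is $\mathcal X$. Let $\pi$ be the representation attached to $f$, and let $\Pi$ be its base change to $F$, obtained through a tower of quadratic extensions [La]. Then

$$(3.2)\qquad L(s,\Pi\otimes\chi\circ N)=\prod_{\eta\in\mathcal X}L_f(s,\chi\eta).$$

Since $f$ is not dihedral, $L(w,\Pi\times\Pi)=\prod_\eta L(w,\pi\times\pi\otimes\eta)$ has a simple pole at $w=1$. Hence $\Pi$ is cuspidal. Theorem 1.2 is now the case $e=2$ of (1.7).

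In Theorem 1.1 the prime $q$ splits completely in $F$, and we may assume that it is odd. We take $A=q$, $B=q^3$, $k=3$ and $M=q^{7/20}$. The four terms of (3.1) are the powers of $q$ with exponents

$$\frac{53}{20},\qquad\frac{157}{60},\qquad\frac{53}{20},\qquad\frac{13}5.$$

So the product (3.2) is $O(q^{53/40+\varepsilon})$, which is (1.2). □

*Proof of Corollary* 1.3. Fix $\kappa>0$. Suppose that the set $\mathcal E$ of discriminants $\kappa x<d\leqslant x$ satisfying (1.4) has at least $\kappa x$ elements. We must bound $x$ independently of $\chi$.

Fix $j$ with $2^{-j}<\varepsilon/2$. By a *segment* we mean the set $\mathcal C$ of primes $p\equiv1\pmod4$ in an interval $(T,2T]$, where $T$ is a power of two. Choose disjoint finite unions of segments $\mathcal P_1,\dots,\mathcal P_j$ such that

$$\mu_i=\sum_{p\in\mathcal P_i}p^{-1}\geqslant10j/\kappa.$$

We use only segments which are large in terms of $j$ and $\kappa$.

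By Chebyshev's inequality, at most $(4\mu_i^{-1}+o(1))x$ integers up to $x$ have fewer than $\mu_i/2$ prime factors in $\mathcal P_i$. So for large $x$ there are at least $2^{-j-1}\kappa x\prod\mu_i$ tuples $(d',p_1,\dots,p_j)$ with $p_i\in\mathcal P_i$ and $d'p_1\cdots p_j\in\mathcal E$. Hence there are segments $\mathcal C_i\subset\mathcal P_i$ for which at least $2^{-2j-1}\kappa x\prod(|\mathcal C_i|/T_i)$ of these tuples have $p_i\in\mathcal C_i$. For them $d'\leqslant x/\prod T_i$. So some one value of $d'$ occurs with a proportion at least $2^{-2j-1}\kappa$ of $\mathcal C_1\times\dots\times\mathcal C_j$.

By a theorem of Erdős [Er], a subset of fixed positive density in a product of $j$ sufficiently large sets contains a product $\prod\{p_i,p_i'\}$ of two-element sets. We obtain $2^j$ elements $d\in\mathcal E$ of comparable size. Their characters $\chi\chi_d$ form a coset of the group $\mathcal X$ generated by the $\chi_{p_ip_i'}$, and only finitely many groups can arise in this way. Comparing (1.3) with (1.4) we find $(qd)^{\varepsilon/4}\ll1$. Since $d>\kappa x$, this bounds $x$. □

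The rest of the paper proves Theorem 1.5. Transferring to $\mathfrak c$ the prime factors of $\mathfrak{ab}$ which lie in $S$ changes $A$ and $B$ by bounded factors. So we assume that $\mathfrak q=\mathfrak{ab}$ is prime to $S$. We may also assume that $Q$ is large and $M\geqslant Q^\varepsilon$.

## 4. The twisted $L$-function as a period

Let $\mathfrak p\mid\mathfrak q$. Denote by $\varpi$ a uniformizer, by $\mathbb F$ the residue field and by $P$ its order. The restriction of $\xi_{\mathfrak p}$ to the units defines a nontrivial character of $\mathbb F^\times$. From now on we call it $\chi_{\mathfrak p}$, or simply $\chi$, and we put $\chi(0)=\chi(\infty)=0$.

Let $g_x=\left(\begin{smallmatrix}\varpi&x\\0&1\end{smallmatrix}\right)$ and $g_\infty=\left(\begin{smallmatrix}1&0\\0&\varpi\end{smallmatrix}\right)$. The cosets $g_xU_{\mathfrak p}$ are indexed by $x\in\mathbb P^1(\mathbb F)$, and $ug_xU_{\mathfrak p}=g_{ux}U_{\mathfrak p}$ for $u\in U_{\mathfrak p}$. Define

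$$(4.1)\qquad W_{\mathfrak p}=P^{-\frac12}\sum_{x\in\mathbb F^\times}\chi(x)\Pi_{\mathfrak p}(g_x)W^0_{\mathfrak p}.$$

Then

$$W_{\mathfrak p}(a(y))=P^{-\frac12}W^0_{\mathfrak p}(a(\varpi y))\sum_x\chi(x)\psi_{\mathfrak p}(xy).$$

This vanishes unless $\varpi y$ is a unit, in which case it is $\bar\chi(\varpi y)$ times a constant of modulus one. So the local zeta integral of $W_{\mathfrak p}$ against $\xi_{\mathfrak p}(y)|y|^{s-1/2}$ has modulus one.

Since $U_{\mathfrak p}$ is doubly transitive on $\mathbb P^1(\mathbb F)$, all pairs of distinct translates in (4.1) have the same inner product. As $\sum\chi(x)=0$, it follows that

$$(4.2)\qquad \|W_{\mathfrak p}\|^2\leqslant2\|W^0_{\mathfrak p}\|^2.$$

At a finite $v\in S$ we let $W_v(a(y))$ be the characteristic function of the units congruent to $1$ modulo $\mathfrak c$. At an infinite $v$ we fix, for each of the two possible characters $\xi_v$, an $\mathrm{O}(2)$-finite vector $W_v$ whose zeta integral at $s$ is nonzero. At all remaining places we take $W^0_{\mathfrak p}$. Let $\varphi\in\Pi$ be the resulting cusp form. The Euler factors at the finite places of $S$ are bounded on the critical line, so

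$$(4.3)\qquad L(s,\Pi\otimes\xi)\ll\int_{\mathbb A^\times/F^\times}|\varphi(a(y))|\,d^\times y.$$

LEMMA 4.1. *We have*

$$(4.4)\qquad L(s,\Pi\otimes\xi)\ll Q^\varepsilon\big(Q^{\frac14}+\sup_y|\varphi(a(y))|\big).$$

*Here $y$ runs over the elements of $F_S^\times$ such that $Q^{-1/2}\leqslant|y|\leqslant Q^{1/2}$, $|y|_v\asymp1$ for finite $v\in S$, and $|y|_v\asymp|y|^{1/r}$ for infinite $v$.*

*Proof.* For $v\in S$ we have $W_v(a(y))\ll\min(1,|y|_v^{-2})$. Let $\mathcal W(y)$ be the product of these majorants and of $|W_{\mathfrak p}(a(y))|$ for $\mathfrak p\notin S$. It changes by a bounded factor when $y$ is multiplied by an element of a fixed small neighborhood of $1$ in $\mathbb A^\times$. So (2.1) gives, with $\sigma=\frac12+\varepsilon$,

$$\varphi(a(y))\ll|y|^{-\sigma}\int_{\mathbb A^\times}\mathcal W(u)|u|^\sigma d^\times u\ll\Big(\frac Q{|y|}\Big)^\sigma\sum_{\mathfrak n}\frac{|\lambda(\mathfrak n)|}{N\mathfrak n^{1+\varepsilon}}\ll\Big(\frac Q{|y|}\Big)^\sigma.$$

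For $w=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ we have $\varphi(a(y))=\varphi(a(y^{-1})w)$. Translation by $w$ replaces $\chi$ by $\bar\chi$ in (4.1), and it replaces the vectors at $S$ by other fixed vectors. Therefore also $\varphi(a(y))\ll(Q|y|)^\sigma$.

By these two bounds, the part of (4.3) outside $Q^{-1/2}\leqslant|y|\leqslant Q^{1/2}$ is $O(Q^{1/4+\varepsilon})$. The remaining domain has measure $O(\log Q)$. The function $|\varphi(a(y))|$ is invariant under $F^\times$ and under the local units outside $S$. Since $\mathcal O_S$ is principal, we can move $y$ into $F_S^\times$, and the $S$-unit theorem gives the stated normalization. □

## 5. Evaluation of the local kernels

For a compactly supported function $h$ on a local or adelic group we put

$$h^\sharp(g)=\int h(gg')\overline{h(g')}\,dg'.$$

Let $\mathfrak p\mid\mathfrak q$, and write $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. We define two functions on $G(F_{\mathfrak p})$ by

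$$(5.1)\qquad K_0(g)=\frac1P\sum_{y\in\mathbb F}\chi(ay+b)\bar\chi(cy+d)\bar\chi(y)\quad\text{if }g\in\mathrm{GL}_2(\mathcal O_{\mathfrak p}),$$

$$(5.2)\qquad K_2(g)=\frac1P\chi(-a)\bar\chi(d)\quad\text{if }g\text{ is integral and }v_{\mathfrak p}(\det g)=2.$$

Each is zero on the elements which have no representative of the indicated kind.

LEMMA 5.1. *Put*

$$h_0=\frac{P^2}{P-1}K_0,\qquad h_1=P^{-\frac12}\sum_{x\in\mathbb F^\times}\chi(x)\mathbf 1_{g_xU_{\mathfrak p}}.$$

*Then $\Pi_{\mathfrak p}(h_0)W_{\mathfrak p}=\Pi_{\mathfrak p}(h_1)W^0_{\mathfrak p}=W_{\mathfrak p}$, and*

$$(5.3)\qquad h_0^\sharp=h_0,\qquad h_1^\sharp=K_0+K_2.$$

*Proof.* The functions of mean zero on $\mathbb P^1(\mathbb F)$ form an irreducible representation of $U_{\mathfrak p}$ of dimension $P$. It contains $\chi$, with $\|\chi\|^2=P-1$, and $PK_0(u)=\langle\chi,u\chi\rangle$. By Schur orthogonality $h_0$ is a self-adjoint idempotent which fixes $\chi$. By (4.1), $W_{\mathfrak p}$ is the image of $\chi$ under a $U_{\mathfrak p}$-equivariant map. This proves the assertions about $h_0$.

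The identity $\Pi_{\mathfrak p}(h_1)W^0_{\mathfrak p}=W_{\mathfrak p}$ is the definition (4.1). Next, $Ph_1^\sharp(g)$ is the sum of $\chi(x)\bar\chi(y)$ over the $x,y\in\mathbb F^\times$ with $gg_yU_{\mathfrak p}=g_xU_{\mathfrak p}$. For $g\in U_{\mathfrak p}$ this sum is $PK_0(g)$.

Suppose $g\notin U_{\mathfrak p}$. If a pair $x,y$ contributes, then for some $u\in\mathrm{GL}_2(\mathcal O_{\mathfrak p})$ the element $g$ is represented by

$$g_xu\begin{pmatrix}1&-y\\0&\varpi\end{pmatrix}\equiv u_{21}\begin{pmatrix}x&-xy\\1&-y\end{pmatrix}\pmod{\mathfrak p}.$$

The determinant has valuation two, and $u_{21}$ is a unit because $g\notin U_{\mathfrak p}$. So all entries are units, $x\equiv a/c$ and $y\equiv-d/c$.

Conversely, let $g$ be integral with $v_{\mathfrak p}(\det g)=2$ and with $ad$ a unit. Then $bc$ is a unit. For $x=a/c$ and $y=-d/c$ we find

$$g_x^{-1}gg_y=\begin{pmatrix}0&-\det g/c\varpi\\c\varpi&0\end{pmatrix}\in\varpi\,\mathrm{GL}_2(\mathcal O_{\mathfrak p}).$$

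Hence $h_1^\sharp(g)=K_2(g)$ outside $U_{\mathfrak p}$. Since $K_2$ vanishes on $U_{\mathfrak p}$, this proves (5.3). □

We next express $K_0$ through the character sum

$$(5.4)\qquad H(t)=P^{-\frac12}\sum_{\substack{u,v\in\mathbb F^\times\\uv=t}}\chi((1-u)(1-v)).$$

We have $H(0)=0$, and $|H(t)|\leqslant2$ by Weil's bound. For $m\not\equiv n\pmod{\mathfrak p}$ we write

$$H_{\mathfrak p}(m,n)=H\Big(\frac n{n-m}\Big).$$

We also let $\rho_{\mathfrak p}(m)$ be $0$, $1$ or $P^{1/2}$ according as $v_{\mathfrak p}(m)$ is $0$, $1$ or at least $2$.

LEMMA 5.2. *On $\mathrm{GL}_2(\mathcal O_{\mathfrak p})$ we have*

$$(5.5)\qquad P^{\frac12}K_0(g)=|\chi(a)|\bar\chi^2(d)\chi(ad-bc)H_{\mathfrak p}(ad,bc)+\sum_{i=1}^4\alpha_i(a,d)\beta_i(b,c).$$

*For each $i$, either $|\alpha_i|\leqslant\rho_{\mathfrak p}(ad)$ and $|\beta_i|\leqslant1$, or $|\alpha_i|\leqslant1$ and $|\beta_i|\leqslant\rho_{\mathfrak p}(bc)$. Moreover*

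$$(5.6)\qquad |K_0(g)|\leqslant\frac{N(b,c,\mathfrak p)}P\ \text{ if }\mathfrak p\mid bc,\qquad |K_0(g)|\leqslant\Big(\frac{N(a,d,\mathfrak p)}P\Big)^{\frac12}\ \text{ if }\mathfrak p\mid ad.$$

*Proof.* We compute in $\mathbb F$. Suppose first that $abcd\neq0$. Put $\delta=ad-bc$, $t=-bc/\delta$ and $u=cy/(cy+d)$. Then

$$(1-u)\Big(1-\frac tu\Big)=\frac{d^2}\delta\cdot\frac{ay+b}{y(cy+d)}.$$

This gives the first term of (5.5), which vanishes if $abcd=0$. In the four remaining cases direct evaluation gives

$$PK_0(g)=\begin{cases}\chi(a/d)(P\,\mathbf 1_{b=c=0}-1)&\text{if }bc=0,\\ \chi^2(a)\bar\chi(bc)\sum_z\chi(1+z)\bar\chi^2(z)&\text{if }d=0,\ a\neq0,\\ \bar\chi^2(d)\chi(bc)\sum_z\bar\chi(z(1+z))&\text{if }a=0,\ d\neq0,\\ \chi(b/c)\sum_z\bar\chi^2(z)&\text{if }a=d=0.\end{cases}$$

The two Jacobi sums have modulus at most $P^{1/2}$, and the last sum has modulus at most $P$. All the assertions follow. □

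## 6. The amplified inequality

Let $\mathcal L$ be the set of primes $\mathfrak l\notin S$ with $\mathfrak l\nmid\mathfrak q$ and $M<N\mathfrak l\leqslant2M$. Let $\epsilon_{\mathfrak l}=\pm1$ be the sign of $\lambda(\mathfrak l)$. The excluded primes contribute $O(M^{1/2}\log Q)$ to (2.3), so

$$\Lambda=\sum_{\mathfrak l\in\mathcal L}|\lambda(\mathfrak l)|\gg M^{1-\varepsilon}.$$

Fix $h_S\in C_c^\infty(G(F_S))$ which acts as the identity on the vector $\prod_{v\in S}W_v$. Let $h$ be the function on $G(\mathbb A)$ with component $h_S$ at $S$, component $h_1$ at each $\mathfrak p\mid\mathfrak a$, component $h_0$ at each $\mathfrak p\mid\mathfrak b$, and component $\sum_{\mathfrak l}\epsilon_{\mathfrak l}T_{\mathfrak l}$ at the remaining places.

Let $\varphi'$ be obtained from $\varphi$ by replacing $W_{\mathfrak p}$ with $W^0_{\mathfrak p}$ for $\mathfrak p\mid\mathfrak a$. By Lemma 5.1 we have $\Pi(h)\varphi'=\Lambda\varphi$, that is,

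$$\Lambda\varphi(g)=\int_{G(F)\backslash G(\mathbb A)}\varphi'(g')\sum_{\gamma\in G(F)}h(g^{-1}\gamma g')\,dg'.$$

By (4.2), $\|\varphi'\|\ll Q^\varepsilon$. Applying Cauchy's inequality and unfolding, we get

$$(6.1)\qquad M^2|\varphi(g)|^2\ll Q^\varepsilon\sum_{\gamma\in G(F)}h^\sharp(g^{-1}\gamma g).$$

We take $g=a(y)$ with $y$ as in Lemma 4.1, and we expand $h^\sharp$ by (2.2) and (5.3). A term of the expansion is determined by two ideals. One is the divisor $\mathfrak d$ of $\mathfrak a$ made up of the primes at which $K_2$ is selected. The other is the index $\mathfrak n$ of the Hecke operator. Either $\mathfrak n=\mathcal O$, with total coefficient $|\mathcal L|\ll M$, or $\mathfrak n=\mathfrak{ll}'$, with coefficient at most two in absolute value. Put $Y=1$ in the first case and $Y=M^2$ in the second, and put

$$D=N\mathfrak d,\qquad X=D^2Y.$$

An element $\gamma$ contributes only if at each place outside $S$ it is represented by an integral matrix whose determinant generates $\mathfrak d^2\mathfrak n$. Since $\mathcal O_S$ is principal, one matrix over $F$ serves at all these places, and it is unique up to an $S$-unit.

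Choose representatives $\delta$ for the generators of $\mathfrak d^2\mathfrak n\mathcal O_S$ modulo squares of $S$-units. There are $O(1)$ of them. By the $S$-unit theorem we can arrange that $|\delta|_v\asymp1$ for finite $v\in S$ and $|\delta|_v\asymp X^{1/r}$ for infinite $v$. Then $\gamma$ has exactly two representatives $\pm\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ whose determinant is one of the $\delta$.

Let $\gamma^*\in M_2(F_S)$ be the matrix $\left(\begin{smallmatrix}a&b/y\\cy&d\end{smallmatrix}\right)$ with its infinite components divided by $X^{1/2r}$. Its determinant lies in a fixed compact subset of $F_S^\times$. Therefore

$$h_S^\sharp(g^{-1}\gamma g)=\Phi(\gamma^*)$$

for a fixed function $\Phi\in C_c^\infty(M_2(F_S))$. In particular the entries are bounded at the finite places of $S$. After multiplying every $\delta$ by the square of a fixed $S$-unit and adjusting $\Phi$, we may assume that $\delta,a,b,c,d\in\mathcal O$. The entries $a,d,b,c$ lie in centered boxes whose sizes are of order

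$$(6.2)\qquad X^{\frac12},\qquad X^{\frac12},\qquad X^{\frac12}|y|,\qquad X^{\frac12}|y|^{-1}.$$

Collecting the terms with the same $\mathfrak d$ and $Y$, we obtain

$$(6.3)\qquad |\varphi(a(y))|^2\ll Q^\varepsilon\max_{\mathfrak d\mid\mathfrak a}\ \max_{Y\in\{1,M^2\}}\frac B{DMY}|\mathcal S|,$$

where

$$(6.4)\qquad \mathcal S=\sum_{a,b,c,d\in\mathcal O}x_{ad-bc}\,\Phi(\gamma^*)\prod_{\mathfrak p\mid\mathfrak d}\chi_{\mathfrak p}(a)\bar\chi_{\mathfrak p}(d)\prod_{\mathfrak p\mid\mathfrak q/\mathfrak d}K_{0,\mathfrak p}(\gamma).$$

The coefficients satisfy $|x_\delta|\leqslant1$. They are supported on $O(Y)$ nonzero elements $\delta\in\mathfrak d^2$, each prime to $\mathfrak q/\mathfrak d$.

We write $\mathcal S=\mathcal S_0+\mathcal S^*$, where $\mathcal S_0$ consists of the singular terms, those with $abcd=0$.

## 7. Estimation of the singular terms

If $\mathfrak p\mid\mathfrak d$, then a nonzero term of (6.4) has $bc\equiv ad\not\equiv0\pmod{\mathfrak p}$. So $\mathcal S_0=0$ unless $\mathfrak d=\mathcal O$, in which case $X=Y$.

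Suppose $bc=0$. By Lemma 2.1(c) there are $O(YQ^\varepsilon)$ pairs $(a,d)$. For each of them the term with $b=c=0$ is $O(1)$. If $b\neq0$ and $c=0$, the term is $O(N(b,\mathfrak q)/Q)$ by (5.6). By (6.2), $b$ lies in a centered box of size $O((YQ)^{1/2})$. So Lemma 2.1(b) gives

$$\frac1Q\sum_{b\neq0}N(b,\mathfrak q)\leqslant\frac1Q\sum_{\mathfrak t\mid\mathfrak q}N\mathfrak t\sum_{0\neq b\in\mathfrak t}1\ll Q^\varepsilon(Y/Q)^{\frac12}.$$

The terms with $b=0$ and $c\neq0$ are estimated in the same way.

Suppose $ad=0$. There are $O(YQ^\varepsilon)$ pairs $(b,c)$. Now we use the second bound of (5.6), and the remaining entry lies in a centered box of size $O(Y^{1/2})$. Each pair again contributes $O(1+Q^\varepsilon(Y/Q)^{1/2})$.

Thus $\mathcal S_0\ll Q^\varepsilon Y(1+(Y/Q)^{1/2})$. Since $Y\leqslant M^2$ and $B\leqslant Q$, we conclude that

$$(7.1)\qquad \frac B{DMY}|\mathcal S_0|\ll Q^\varepsilon\Big(\frac BM+Q^{\frac12}\Big).$$

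## 8. Estimation of the $L$-value – Conclusion

The sum $\mathcal S^*$ reduces to bilinear forms of the following type. Let $\mathfrak r$ be a squarefree ideal of norm $R$, prime to $2$, with a nontrivial character $\chi_{\mathfrak p}$ given for each $\mathfrak p\mid\mathfrak r$. Put $H_{\mathfrak r}=\prod_{\mathfrak p\mid\mathfrak r}H_{\mathfrak p}$. Let $\mathfrak e$ be an ideal prime to $\mathfrak r$, let $Y\geqslant1$, and put $X=YN\mathfrak e$.

Let $x_\delta$ be supported on the elements of $\mathfrak e$ prime to $\mathfrak r$, with $|x_\delta|\leqslant1$. For sequences $\alpha,\beta$ supported on $\mathcal O\cap\mathcal B(X)$ we set

$$(8.1)\qquad \mathcal H=\sum_m\sum_n\alpha_m\beta_nx_{m-n}H_{\mathfrak r}(m,n),\qquad \|\alpha\|=\Big(\frac1X\sum_m|\alpha_m|^3\Big)^{\frac13}.$$

PROPOSITION 8.1. *For any integer $k\geqslant2$,*

$$(8.2)\qquad \mathcal H\ll R^\varepsilon\|\alpha\|\|\beta\|XY\Delta(R)^{\frac1{2k}},\qquad\text{where}\quad\Delta(R)=\frac1{Y^{k-1}}+\frac{R^{\frac12}}X+\frac1{R^{\frac12}}.$$

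*The implied constant depends only on $F,k$ and $\varepsilon$.*

We postpone the proof and finish that of Theorem 1.5.

In $\mathcal S^*$ we keep the box conditions (6.2) and expand $\Phi$ by Fourier inversion on $M_2(F_S)$. The Fourier transform of $\Phi$ is integrable, and a character of $M_2(F_S)$ is a product of functions of the four entries. So, at the cost of a constant, we may replace $\Phi(\gamma^*)$ by a function of $(a,d)$ times a function of $(b,c)$, both of modulus one.

Next we insert (5.5) at every prime dividing $\mathfrak q/\mathfrak d$ and multiply out. This produces the factor $(Q/D)^{-1/2}$ and $O(Q^\varepsilon)$ terms. To each term belongs a factorization $\mathfrak q/\mathfrak d=\mathfrak r\mathfrak s_1\mathfrak s_2$. Here $\mathfrak r$ collects the primes at which the first term of (5.5) is chosen, while $\mathfrak s_1$ and $\mathfrak s_2$ collect those at which the majorant is $\rho_{\mathfrak p}(ad)$ and $\rho_{\mathfrak p}(bc)$ respectively.

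We absorb the factors $\chi_{\mathfrak p}(ad-bc)$ into $x_{ad-bc}$ and group the variables according to $m=ad$ and $n=bc$. The result is a form (8.1) with $\mathfrak e=\mathfrak d^2$, after $X$ and $Y$ are multiplied by a constant. Its coefficients are supported on nonzero $m,n$, and by Lemma 2.1(c)

$$\alpha_m\ll Q^\varepsilon\prod_{\mathfrak p\mid\mathfrak s_1}\rho_{\mathfrak p}(m),\qquad\beta_n\ll Q^\varepsilon\prod_{\mathfrak p\mid\mathfrak s_2}\rho_{\mathfrak p}(n).$$

Hence by Lemma 2.1(b)

$$\|\alpha\|^3\ll\frac{Q^\varepsilon}X\sum_{\mathfrak t\mid\mathfrak s_1}N\mathfrak t^{\frac32}\frac X{N(\mathfrak s_1\mathfrak t)}\ll Q^\varepsilon N\mathfrak s_1^{-\frac12},$$

and similarly for $\beta$. So $\|\alpha\|\|\beta\|\ll Q^\varepsilon N(\mathfrak s_1\mathfrak s_2)^{-1/6}$. On the other hand $\Delta(R)\leqslant N(\mathfrak s_1\mathfrak s_2)^{1/2}\Delta(Q/D)$. Since $\frac1{4k}<\frac16$, Proposition 8.1 gives

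$$\mathcal S^*\ll Q^\varepsilon(Q/D)^{-\frac12}D^2Y^2\Delta(Q/D)^{\frac1{2k}}.$$

Therefore

$$(8.3)\qquad \frac B{DMY}|\mathcal S^*|\ll Q^\varepsilon\frac{BD^{\frac32}Y}{Q^{\frac12}M}\Big(\frac1{Y^{k-1}}+\frac{Q^{\frac12}}{D^{\frac52}Y}+\frac{D^{\frac12}}{Q^{\frac12}}\Big)^{\frac1{2k}}.$$

The right side increases with $D$ and with $Y$. At $D=A$ and $Y=M^2$ it is the second term of (1.6). That term is at least $AB^{1/2}\geqslant Q^{1/2}$, so it also absorbs the terms $Q^{1/2}$ arising from (4.4) and (7.1).

Combining (4.4), (6.3), (7.1) and (8.3), we obtain Theorem 1.5. It remains to prove Proposition 8.1.

## 9. Bilinear forms $\mathcal H$

Let $0\leqslant w\leqslant1$ be a dilate of a fixed smooth function on $\mathbb R^r$, equal to $1$ on $\mathcal B(X)$ and supported in $\mathcal B(2X)$. Consider the matrix

$$\mathcal M(m,n)=w(m)w(n)x_{m-n}H_{\mathfrak r}(m,n),\qquad m,n\in\mathcal O.$$

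Its entries vanish unless $m\equiv n\pmod{\mathfrak e}$. So $\mathcal M$ is a direct sum of $X/Y$ blocks $\mathcal M_\theta$, one for each class $\theta$ modulo $\mathfrak e$. Their operator norms satisfy

$$\sum_\theta\|\mathcal M_\theta\|^{2k}\leqslant\mathcal T,\qquad\text{where}\quad\mathcal T=\operatorname{Tr}(\mathcal M\mathcal M^*)^k.$$

Let $a_\theta$ and $b_\theta$ be the $\ell_2$-norms of $\alpha$ and $\beta$ on the class $\theta$. A class has $O(Y)$ points in $\mathcal B(X)$, so $\sum a_\theta^3\ll Y^{1/2}X\|\alpha\|^3$, and likewise for $b_\theta$. By Hölder's inequality

$$(9.1)\qquad |\mathcal H|\leqslant\sum_\theta a_\theta b_\theta\|\mathcal M_\theta\|\leqslant\Big(\sum_\theta a_\theta^3\Big)^{\frac13}\Big(\sum_\theta b_\theta^3\Big)^{\frac13}\Big(\frac XY\Big)^{\frac13-\frac1{2k}}\mathcal T^{\frac1{2k}}\ll\|\alpha\|\|\beta\|X\Big(\frac{Y\mathcal T}X\Big)^{\frac1{2k}}.$$

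So (8.2) will follow from

$$(9.2)\qquad \mathcal T\ll R^\varepsilon\big(XY^k+Y^{2k-1}(R^{\frac12}+XR^{-\frac12})\big).$$

We expand the trace and write its $2k$ indices as $u+z_1,\dots,u+z_{2k}$, with $z_1=z_{2k+1}=0$. In a nonzero term every $z_j$ lies in $\mathfrak e$ and in a centered cube of size $O(X)$, so it has $O(Y)$ possible values. Moreover every difference $z_j-z_{j+1}$ is prime to $\mathfrak r$. The coefficients $x$ depend only on these differences and not on $u$. Hence

$$(9.3)\qquad \mathcal T\leqslant\sum_{\mathbf z}|\mathcal U(\mathbf z)|,\qquad\mathcal U(\mathbf z)=\sum_{u\in\mathcal O}V(u)\Psi(u),$$

where $V(u)=\prod_jw(u+z_j)^2$ and

$$(9.4)\qquad \Psi(u)=\prod_{j=1}^kH_{\mathfrak r}(u+z_{2j-1},u+z_{2j})\overline{H_{\mathfrak r}(u+z_{2j+1},u+z_{2j})}.$$

We need the following estimate for complete sums, which is proved in §10.

LEMMA 9.1. *Let $\mathfrak r=\mathfrak p$ be prime, with residue field $\mathbb F$ of order $P$. Suppose $z_j\not\equiv z_{j+1}\pmod{\mathfrak p}$ for $1\leqslant j\leqslant2k$. For an additive character $\psi$ of $\mathbb F$ put*

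$$\Sigma(\mathbf z,\psi)=\sum_{u\in\mathbb F}\Psi(u)\psi(u).$$

*Then $\Sigma(\mathbf z,\psi)\ll_kP^{1/2}$, unless $\psi$ is trivial and the $z_j$ take at most $k+1$ distinct values modulo $\mathfrak p$.*

In the excluded case we use the trivial bound $4^kP$. Let $\mathfrak g(\mathbf z)$ be the product of the primes $\mathfrak p\mid\mathfrak r$ modulo which the $z_j$ take at most $k+1$ values.

By Poisson summation

$$\mathcal U(\mathbf z)=\frac1{R\sqrt{N\mathfrak D}}\sum_{\mu\in(\mathfrak{rD})^{-1}}\hat V(\mu)\sum_{u\ (\mathrm{mod}\ \mathfrak r)}\Psi(u)e(\operatorname{Tr}\mu u).$$

Uniformly in $\mathbf z$ we have $\hat V(\mu)\ll X(1+X^{1/r}\max_v|\mu|_v)^{-r-1}$. The inner sum factors over the primes of $\mathfrak r$. By Lemma 9.1 the term $\mu=0$ is $O(XR^\varepsilon(N\mathfrak g(\mathbf z)/R)^{1/2})$.

For $\mu\neq0$ the inner sum is $O(R^\varepsilon(RN\mathfrak t)^{1/2})$, where $\mathfrak t$ is the largest divisor of $\mathfrak r$ with $\mu\in\mathfrak t(\mathfrak{rD})^{-1}$. By Lemma 2.1(b) and a dyadic decomposition, the sum of $|\hat V(\mu)|$ over the nonzero elements of this ideal is $O(R/N\mathfrak t)$. Summing over $\mathfrak t$, we get

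$$(9.5)\qquad \mathcal U(\mathbf z)\ll R^\varepsilon\big(R^{\frac12}+X(N\mathfrak g(\mathbf z)/R)^{\frac12}\big).$$

There are $O(Y^{2k-1})$ tuples $\mathbf z$, so the first term is acceptable in (9.2). For the second term it suffices to show that, for each $\mathfrak g\mid\mathfrak r$,

$$(9.6)\qquad \#\{\mathbf z:\mathfrak g(\mathbf z)=\mathfrak g\}\ll R^\varepsilon\big(Y^k+Y^{2k-1}/N\mathfrak g\big).$$

Let $t_1=0,t_2,\dots,t_\nu$ be the distinct entries of $\mathbf z$ in order of appearance. They determine $\mathbf z$ up to $O(1)$ possibilities. The tuples with $\nu\leqslant k+1$ number $O(Y^k)$.

Suppose $\nu=k+1+\ell$ with $\ell\geqslant1$. Let $\mathfrak g_i$ be the product of the primes dividing $\mathfrak g$ modulo which $t_i$ is congruent to an earlier entry. Every prime of $\mathfrak g$ divides at least $\ell$ of the $\mathfrak g_i$, so $\prod N\mathfrak g_i\geqslant N\mathfrak g^\ell$.

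There are $O(R^\varepsilon)$ choices for the ideals $\mathfrak g_i$. Once they and $t_1,\dots,t_{i-1}$ are given, $t_i$ lies in one of $O(R^\varepsilon)$ classes modulo $\mathfrak e\mathfrak g_i$. By Lemma 2.1(a) it then has $O(R^\varepsilon Y/\min(N\mathfrak g_i,Y))$ possible values.

Write $\min(N\mathfrak g,Y)=N\mathfrak g^\tau$ with $0\leqslant\tau\leqslant1$. Since $N\mathfrak g_i\leqslant N\mathfrak g$, we have $\min(N\mathfrak g_i,Y)\geqslant N\mathfrak g_i^\tau$. Hence

$$\prod_{i=2}^\nu\min(N\mathfrak g_i,Y)\geqslant\min(N\mathfrak g,Y)^\ell.$$

So the number of tuples with this value of $\nu$ is $O(R^\varepsilon Y^{k+\ell}\min(N\mathfrak g,Y)^{-\ell})$. If $N\mathfrak g\geqslant Y$ this is $O(R^\varepsilon Y^k)$. Otherwise it is $O(R^\varepsilon Y^{2k-1}/N\mathfrak g)$, because $1\leqslant\ell\leqslant k-1$. This proves (9.6), and with it (9.2) and Proposition 8.1.

## 10. Estimation of $\Sigma(\mathbf z,\psi)$

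We begin by recalling the properties of $H(t)$. Let $\psi_0$ be a nontrivial additive character of $\mathbb F$, and let $\tau(\bar\chi)$ be the Gauss sum formed with it. The substitution $x_i=u_iy_i$ shows that

$$\tau(\bar\chi)^2P^{\frac12}H(t)=\sum_{\substack{x_1,x_2,y_1,y_2\in\mathbb F^\times\\x_1x_2=ty_1y_2}}\psi_0(x_1+x_2-y_1-y_2)\bar\chi(y_1y_2).$$

Up to sign, the right side is the trace function of Katz's hypergeometric sheaf with parameters $(1,1;\chi,\chi)$. Since $\chi\neq1$, Theorem 8.4.2 of [Ka] applies. After a constant twist it provides a sheaf $\mathcal F$ with the following properties:

- It is lisse of rank two on $\mathbb P^1-\{0,1,\infty\}$, where its trace function is $H$.
- It is pure of weight zero and geometrically irreducible.
- It is tame at $0$, $1$ and $\infty$.
- Its local monodromy is a single unipotent Jordan block at $0$ and a nontrivial pseudoreflection at $1$.

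The geometric monodromy group of $\mathcal F$ is reductive and contains a nontrivial unipotent element. Hence it contains $\mathrm{SL}_2$.

Regard $z_1,z_2,\dots,z_{2k},z_1$ as a closed walk in $\mathbb F$. The factor of (9.4) attached to the $j$-th step is the trace function of a sheaf $\mathcal F_j$, which is the pullback of $\mathcal F$ or of its dual by an affine map. All the $\mathcal F_j$ are lisse on the affine curve $C=\mathbb A^1-\{-z_1,\dots,-z_{2k}\}$, and the omitted points contribute $O_k(1)$ to $\Sigma(\mathbf z,\psi)$. Let $\mathcal L_\psi$ be the Artin–Schreier sheaf, and put

$$\mathcal G=\mathcal F_1\otimes\dots\otimes\mathcal F_{2k}\otimes\mathcal L_\psi.$$

This sheaf has rank $4^k$. It is tame at the finite singularities, and its Swan conductor at infinity is at most $4^k$. By the Euler–Poincaré formula its Betti numbers on $C$ are bounded in terms of $k$. The trace formula and Deligne's theorem [De] therefore give $\Sigma(\mathbf z,\psi)\ll_kP^{1/2}$, provided that $\mathcal G$ has no geometric coinvariants.

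If $\psi$ is nontrivial, then $\mathcal G$ is totally wild at infinity, because every $\mathcal F_j$ is tame there. So it has no coinvariants.

Suppose that $\psi$ is trivial and that the walk visits at least $k+2$ points. Its graph is connected, so it has at least $k+1$ distinct undirected edges. As there are only $2k$ steps, some edge is traversed exactly once, say at the $i$-th step.

The finite points at which $\mathcal F_j$ has nonscalar local monodromy are exactly $-z_j$ and $-z_{j+1}$. Hence, for $j\neq i$, the sheaf $\mathcal F_i$ is not geometrically isomorphic to a twist of $\mathcal F_j$ by a sheaf of rank one. The same holds for the dual of $\mathcal F_j$, since in rank two the dual is such a twist.

Choose one sheaf from each class of the $\mathcal F_j$ under twisting. By the Goursat–Kolchin–Ribet criterion ([Ka], Proposition 1.8.2), the derived group of the connected geometric monodromy group of their direct sum is the full product of their groups $\mathrm{SL}_2$. Consequently the geometric monodromy group of $\bigoplus_j\mathcal F_j$ contains a copy of $\mathrm{SL}_2$ which acts on $\mathcal F_i$ by the standard representation. On every other $\mathcal F_j$ it acts by scalars, hence trivially. As a representation of this subgroup, $\mathcal G$ is a sum of copies of the standard representation, so it has no coinvariants.

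This proves Lemma 9.1 and completes the proof of Theorem 1.5. □
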